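\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\f}{f\times \chi}
\newcommand{\summ}{\mathop{{\sum}^{\star}}}
\newcommand{\chiq}{\chi \bmod q}
\newcommand{\chid}{\chi \bmod d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Gm}{\mathbb{G}_m}

\begin{document}

\baselineskip=17pt

\title[Twists of Hecke $L$-functions and long Dirichlet polynomials]{The first moment of Dirichlet twists of Hecke $L$-functions against a long Dirichlet polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Fix a holomorphic Hecke eigenform $f$ for $SL_2(\mathbb Z)$ and write $a_f(n)$ for its Hecke eigenvalues, scaled so that Deligne's bound reads $|a_f(n)|\le d(n)$. We also allow $f$ to be the Eisenstein series with $a_f(n)=d(n)$. For a Dirichlet character $\chi$ and $\Re(s)>1$ put
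\begin{align*}
L(\f,s)=\sum_{n\ge 1}\frac{a_f(n)\chi(n)}{n^s},
\end{align*}
which is $L(s,\chi)^2$ in the Eisenstein case. Suppose that $\chi$ is primitive of modulus $q>1$, with Gauss sum $\tau(\chi)$ and $\chi(-1)=\pm1$. Then $L(\f,s)$ is entire and
\begin{align}\label{fe}
L(\f,s)=\frac{\tau(\chi)^2}{q^{2s}}\,\gamma_{\pm}(s)\,L(f\times\overline{\chi},1-s).
\end{align}
The gamma factor $\gamma_\pm$ does not depend on $q$. For $\sigma<1$ it is holomorphic and satisfies $\gamma_\pm(\sigma+it)\ll_\sigma(1+|t|)^{1-2\sigma}$.

The second moment of $L(\f,\half)$ over the primitive characters to one large modulus is now well understood. For cusp forms, Stefanicki \cite{stef} evaluated it when $q$ has few prime factors, and Gao, Khan and Ricotta \cite{gkr} did so for almost all $q$. Power savings followed for factorable moduli \cite{bm}, for primes \cite{bfkmm,kms}, and finally for all moduli \cite{mqw,pascadi,bp}. The Eisenstein case for primes is due to Young \cite{young}. All of this work uses the fact that the two root numbers in $L(\f,\half)\overline{L(g\times\chi,\half)}$ cancel. If the complex conjugate is removed they do not, and no asymptotic formula is known for prime $q$. That problem is closely related to the distribution of the divisor function $d_4$ in progressions to moduli beyond $X^{1/2}$, which is also open.

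Here we keep the first factor and replace the unconjugated second factor by an arbitrary Dirichlet polynomial. Let $\star$ restrict a sum to primitive characters, let $\phi^\star(q)$ be their number, and define
\begin{align*}
\M(m)=\frac{1}{\phi^\star(q)}\summ_{\chiq}L(\f,\half)\chi(m).
\end{align*}
These twisted first moments resolve the second moment, since
\begin{align}\label{parseval}
\sum_{m\le q}|\M(m)|^2=\frac{\phi(q)}{\phi^\star(q)^2}\summ_{\chiq}|L(\f,\half)|^2.
\end{align}
For prime $q$ it is known that $\M(1)\sim 1$ and that $\M(m)$ is small for each small $m>1$ (cf.\ \cite{bfkmms}). We ask how large $M$ can be before the terms $1<m\le M$ make a visible contribution to (\ref{parseval}). For prime $q$, completion of sums allows $M=q^{1/2-\delta}$, and the bilinear estimates of Fouvry, Kowalski, Michel and Sawin \cite{fkms} go a little beyond $q^{1/2}$. In the Eisenstein case, Khan, Mili\'cevi\'c and Ngo \cite{kmn} treated the corresponding average against a product of two mollifiers of total length $q^{5/8-\epsilon}$. We obtain the best possible exponent for $M$, with no restriction on the number of prime factors of $q$.

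\begin{theorem}\label{mainthm}
Let $0<\delta<1$. For every odd squarefree $q>1$ we have
\begin{align}
|\M(1)-1|^2+\sum_{1<m\le q^{1-\delta}}|\M(m)|^2\ll q^{-\delta^2/25}.
\end{align}
In particular, for any complex numbers $\alpha_m\ll_\epsilon m^\epsilon$,
\begin{align}\label{poly}
\frac{1}{\phi^\star(q)}\summ_{\chiq}L(\f,\half)\sum_{m\le q^{1-\delta}}\frac{\alpha_m\chi(m)}{\sqrt m}=\alpha_1+O\big(q^{-\delta^2/60}\big).
\end{align}
\end{theorem}

\noindent An even squarefree modulus has no primitive characters, so nothing is lost by taking $q$ odd. The length $q^{1-\delta}$ cannot be replaced by $q$, because (\ref{parseval}) is $\gg\log q$ for prime $q$.

The same method passes the square root barrier for the convolution of $a_f$ with any shorter sequence.

\begin{theorem}\label{apthm}
Let $0<\delta<\half$ and $\eta=\delta^2/100$. Let $|\alpha_m|\le1$, with $\alpha_m=0$ for $m>X^{1/2-\delta}$. For every squarefree $q\le X^{1/2+\eta}$ and every $b$ coprime to $q$ we have
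\begin{align}\label{ap}
\sum_{\substack{mn\le X\\ mn\equiv b\bmod q}}\alpha_m a_f(n)-\frac1{\phi(q)}\sum_{\substack{mn\le X\\ (mn,q)=1}}\alpha_m a_f(n)\ll\frac{X^{1-\eta}}{q}.
\end{align}
\end{theorem}

\noindent There is no average over $q$ or $b$ here. The Generalized Riemann Hypothesis bounds the left hand side of (\ref{ap}) by $X^{1/2+\epsilon}$, which says nothing once $q\ge X^{1/2}$. For moduli of this size, Weil's bound handles $\alpha$ supported on $m\le X^{1/4-\delta}$. The barrier was passed for $d_3$ by Friedlander and Iwaniec \cite{fi}, and for $1*a_f$ and prime moduli by Kowalski, Michel and Sawin \cite{kms}. Those results concern the constant sequence $\alpha_m=1$, whereas in Theorem \ref{apthm} it is arbitrary.

Our results stop short of the case in which both factors have the same length. Thus we do not settle the unconjugated second moment, or the problem of $d_4$.

Both theorems come from a bound for bilinear forms. For $(x,q)=1$ write
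\begin{align*}
S(x;q)=\sum_{\substack{y\bmod q\\ (y,q)=1}}e\Big(\frac{y+x\overline y}{q}\Big)=\frac1{\phi(q)}\sum_{\chiq}\tau(\chi)^2\overline\chi(x),
\end{align*}
and let $S^\star(x;q)$ be the last expression restricted to primitive characters.

\begin{theorem}\label{bilinear}
Let $0<\delta<1$, let $q$ be odd and squarefree, and let $(b,q)=1$. If $\alpha_m$ and $\beta_n$ are supported on the integers in $[1,q^{1-\delta}]$ coprime to $q$, then
\begin{align}
\sum_{m,n}\alpha_m\beta_nS(b\overline mn;q)\ll q^{1-\delta^2/40}\|\alpha\|_2\|\beta\|_2 .
\end{align}
The same bound holds with $S^\star$ in place of $S$.
\end{theorem}

\noindent Orthogonality of characters gives $q\|\alpha\|_2\|\beta\|_2$, so we save a power as soon as the sums are incomplete by a power. For the kernel $S(mn;q)$ and prime $q$, a saving of this kind was derived by Shkredov \cite{shk} from growth in $SL_2(\mathbb F_q)$. Pascadi \cite{pascadi} and Blomer and Pascadi \cite{bp} also use $SL_2$ to study that kernel, through the moments of its singular values. For our kernel the inversion of $m$ leads outside this group.

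We too take a high moment, and we estimate it by $\ell$-adic cohomology. This shows that at most $q^\epsilon$ singular values can be comparable to the trivial bound. On the other hand, the kernel is unchanged by $(m,n)\mapsto(lm,ln)$, so one large singular value produces a power of $q$ of them on a slightly longer interval. The idea of playing a trace against a multiplicity goes back to Sarnak and Xue \cite{sx} (see also \cite{bg}). Lengthening a sum by prime multiples is a device used in Heath-Brown's quadratic large sieve \cite{hb}.

Implied constants are allowed to depend on $f$, $\delta$ and $\epsilon$. The small positive number $\epsilon$ may change from line to line.

\section{Proof of Theorem \ref{mainthm}}

We begin with two familiar facts, for which see \cite[Section 3.3, Theorem 5.3]{iwakow}.

\begin{lemma}[\bf Orthogonality]\label{ortho}
If $(n,q)=1$ then
\begin{align}
\summ_{\chiq}\chi(n)=\sum_{\substack{d|q\\ n\equiv1\bmod d}}\mu(q/d)\phi(d).
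\end{align}
\end{lemma}

\begin{lemma}[\bf Approximate functional equation]\label{afe}
Let $\chi$ be primitive modulo $q>1$ with $\chi(-1)=\pm1$, and let $Z>0$. Then
\begin{multline}\label{afeq}
L(\f,\half)=\sum_n\frac{a_f(n)\chi(n)}{\sqrt n}W_\pm\Big(\frac n{qZ}\Big)\\
+\gamma_\pm(\half)\frac{\tau(\chi)^2}{q}\sum_n\frac{a_f(n)\overline\chi(n)}{\sqrt n}W_\pm\Big(\frac{nZ}q\Big),
\end{multline}
where $W_\pm(x)=1+O(x^{1/4})$ and $W_\pm(x)\ll_Cx^{-C}$ for every $C>0$.
\end{lemma}

\noindent Put $M=q^{1-\delta}$ and $Z=q^{9\delta/10}$. With a negligible error we may cut the first sum in (\ref{afeq}) at $n\le q^{1+\epsilon}Z$ and the second at $n\le q^{1+\epsilon}/Z$. Only $m$ and $n$ coprime to $q$ contribute, and $\phi^\star(q)=\prod_{p|q}(p-2)\gg q^{1-\epsilon}$. Any function of the parity of $\chi$ is a linear combination of $1$ and $\chi(-1)$, so the parity does no more than introduce a sign into the congruences below.

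\subsection{The first sum}
The term $m=n=1$ contributes $1+O(q^{-1/4})$ to $\M(1)$. For the other terms we apply Lemma \ref{ortho} and split $n$ into dyadic ranges. For $d|q$ and $1\le N\le q^{1+\epsilon}Z$ let
\begin{align*}
\rho(m)=\#\{N\le n<2N:\ mn\equiv\pm1\bmod d,\ mn>1\}.
\end{align*}
The pair $(d,N)$ contributes $\ll q^{\epsilon-1}dN^{-1/2}\rho(m)$ to $\M(m)$. We have $\rho(m)\ll1+N/d$, and the divisor bound gives $\sum_{m\le M}\rho(m)\ll q^\epsilon MN/d$. Hence
\begin{align}\label{first}
\sum_{m\le M}\frac{d^2\rho(m)^2}{q^2N}\ll q^\epsilon\frac{M(d+N)}{q^2}\ll q^{\epsilon-\delta/10}.
\end{align}
There are $O(q^\epsilon)$ pairs $(d,N)$, so this is acceptable.

\subsection{The dual sum}
The second sum in (\ref{afeq}) contributes to $\M(m)$ an expression of the form
\begin{align*}
\frac{\phi(q)}{q\,\phi^\star(q)}\sum_{\pm}\ \sum_{\substack{n\le q^{1+\epsilon}/Z\\ (n,q)=1}}\beta_n^\pm S^\star(\pm\overline mn;q),
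\end{align*}
where $\beta_n^\pm\ll d(n)n^{-1/2}$ does not depend on $m$. We apply Theorem \ref{bilinear} with $9\delta/10-\epsilon$ in place of $\delta$. By duality, the sum over $m\le M$ of the squared modulus of this expression is
\begin{align}\label{dual}
\ll q^{\epsilon-81\delta^2/2000}\ll q^{-\delta^2/25}.
\end{align}
Together (\ref{first}) and (\ref{dual}) give the first assertion of the theorem, and (\ref{poly}) follows by Cauchy's inequality.

\section{Proof of Theorem \ref{apthm}}

Let $T=X^{2\eta}$. Choose a smooth function $0\le V\le 1$ that is supported on $[1/T,1+1/T]$, equals $1$ on $[2/T,1]$, and satisfies $V^{(j)}\ll_jT^j$. Replacing the condition $mn\le X$ by the weight $V(mn/X)$ changes the left hand side of (\ref{ap}) by $O(X^{1-2\eta+\epsilon}/q)$. On sorting the non-principal characters by conductor, the smoothed difference becomes
\begin{align}\label{mellin}
\frac1{\phi(q)}\sum_{\substack{d|q\\ d>1}}\ \summ_{\chid}\frac{\overline\chi(b)}{2\pi i}\int_{(2)}\widetilde V(s)X^sD_d(\chi,s)L(\f,s)\,ds.
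\end{align}
Here $\widetilde V$ is the Mellin transform of $V$, which is entire, and
\begin{align*}
D_d(\chi,s)=\sum_{(m,q)=1}\frac{\alpha_m\chi(m)}{m^s}\prod_{p|\frac qd}\Big(1-\frac{a_f(p)\chi(p)}{p^s}+\frac{\chi(p^2)}{p^{2s}}\Big).
\end{align*}
Expand the product as $\sum_{j|(q/d)^2}c_j\chi(j)j^{-s}$. We have $\sum_j|c_j|\ll q^\epsilon$ and $d^2j\le q^2$, and $(j,d)=1$ because $q$ is squarefree.

Move the line of integration to $\Re(s)=-C$ for a large constant $C$, apply (\ref{fe}), and expand $L(f\times\overline\chi,1-s)$ as a series over $n$. On this line $\widetilde V(s)\ll_{B,C}T^{C+1}(1+|s|/T)^{-B}$ for every $B$. The term indexed by $(m,j,n)$ is therefore
\begin{align*}
\ll_C X^{O(1)}\frac{|a_f(n)|}{n}\Big(\frac{T^3d^2jm}{Xn}\Big)^C,
\end{align*}
with an absolute exponent $O(1)$. Since $T^3d^2jm/X\le X^{1/2-\delta+8\eta}$, the terms with
\begin{align*}
n>Y:=X^{1/2-\delta+9\eta}
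\end{align*}
are negligible. For the remaining terms we move the line to $\Re(s)=\half$, where $\gamma_\pm(s)\ll1$ and $\int|\widetilde V(s)\,ds|\ll\log X$. The sum over $\chi$ then produces $S^\star(\pm b\,\overline{jm}\,n;d)$, and the coefficients $\alpha_mm^{-s}$ and $a_f(n)n^{s-1}$ have $\ell^2$ norm $\ll X^\epsilon$. So, apart from a negligible error, (\ref{mellin}) is
\begin{align}\label{reduce}
\ll\frac{X^{1/2+\epsilon}}q\max_{\substack{d|q\\ d\text{ odd}}}\mathcal B_d,
\end{align}
where $\mathcal B_d$ is the maximum over $(b',d)=1$ of the operator norm of the matrix $S^\star(b'\overline mn;d)$, indexed by $m,n\le Y$ coprime to $d$. It suffices to show that $\mathcal B_d\ll X^{1/2-3\eta/2}$.

\subsection{Small conductors}
Suppose that $d\le X^{1/2-2\eta}$. On one complete set of reduced residues the matrix has norm at most $d$. Hence $\mathcal B_d\le d+Y\ll X^{1/2-2\eta}$.

\subsection{Large conductors}
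Suppose that $X^{1/2-2\eta}<d\le X^{1/2+\eta}$, so that $X^{0.495}<d\le X^{0.6}$. Then
\begin{align*}
Y\le dX^{11\eta-\delta}\le dX^{-0.9\delta}\le d^{1-3\delta/2},
\end{align*}
and Theorem \ref{bilinear} gives
\begin{align*}
\mathcal B_d\ll d^{1-9\delta^2/160}\le X^{1/2+\eta-5\eta/2}.
\end{align*}
Theorem \ref{apthm} now follows from (\ref{reduce}).

\section{Proof of Theorem \ref{bilinear}}

Let $U$ be the operator on $\ell^2((\mathbb Z/q\mathbb Z)^\times)$ with matrix
\begin{align*}
U(n,m)=q^{-1}S(b\overline mn;q)\qquad\text{or}\qquad U(n,m)=q^{-1}S^\star(b\overline mn;q).
\end{align*}
Characters are eigenvectors of $U$, with eigenvalues of modulus $|\tau(\chi)|^2/q$ or $0$. Thus $\|U\|\le1$. Write $U_Y$ for the submatrix with $1\le m,n\le Y$. We must show that $\|U_M\|\ll q^{-\delta^2/40}$ for $M=q^{1-\delta}$, and we may assume that $q$ is large.

Let $E_h$ denote multiplication by $n\mapsto e(hn/q)$. For $\mathbf h,\mathbf u\in\mathbb Z^r$ put
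\begin{align}\label{word}
\mathcal T_q(\mathbf h,\mathbf u)=\tr\prod_{i=1}^r\big(E_{u_i}UE_{h_i}U^*E_{-u_i}\big).
\end{align}
Indices are read modulo $r$. Call an index $i$ \emph{good modulo $p$} if $p\nmid h_i$ and $u_i\not\equiv u_j\bmod p$ for all $j\ne i$. The next lemma will be proved in the final section.

\begin{lemma}\label{tracelemma}
Let $r\ge2$ and let $p$ be an odd prime. If two consecutive indices are good modulo $p$, then $\mathcal T_p(\mathbf h,\mathbf u)\ll_r1$, uniformly in $p$, $b$, $\mathbf h$ and $\mathbf u$.
\end{lemma}

\noindent The trivial bound is $p$. The variables will be confined to very short intervals, so it matters that the exceptional set is this explicit. A bound valid only outside an unspecified hypersurface would not suffice.

\subsection{A high moment}
\begin{lemma}\label{moment}
Let $r\ge4$, $H=\lceil q^{4/r}\rceil$ and $Y=q/(6H)$. Then
\begin{align}
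\tr\,(U_Y^*U_Y)^r\ll_{r}q^\epsilon.
\end{align}
\end{lemma}

\proof
Let $R=H^{-1}\sum_{h=1}^HE_h$. This is multiplication by a function whose real part is at least $\half$ on $[1,Y]$. So the singular values of $U_Y$ are at most $4$ times the corresponding singular values of $RUR$. Define
\begin{align*}
B=\frac1H\sum_{u=1}^HE_u\,URR^*U^*E_{-u}.
\end{align*}
By convexity, every vector $v$ satisfies
\begin{align*}
\langle Bv,v\rangle=\frac1H\sum_{u=1}^H\|(UR)^*E_{-u}v\|^2\ge\|(RUR)^*v\|^2.
\end{align*}
The min-max principle now gives
\begin{align}\label{expect}
\tr\,(U_Y^*U_Y)^r\le16^r\tr B^r=16^r\,\mathbb E\,\mathcal T_q(\mathbf h,\mathbf u).
\end{align}
In the expectation the $2r$ variables are independent, each $u_i$ is uniform on $\{1,\dots,H\}$, and each $h_i$ is the difference of two independent such variables. Note that each variable lies in a given class modulo $D$ with probability at most $2/\min(D,H)$.

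By the Chinese remainder theorem, $U$ and $E_h$ are tensor products of the corresponding operators modulo the primes $p|q$. At $p$, the parameter $b$ is multiplied by $\overline{(q/p)}^{\,2}$ and $h$ by $\overline{(q/p)}$, which does not affect whether an index is good. Thus (\ref{word}) is a product of local traces. Let $D(\mathbf h,\mathbf u)$ be the product of those $p|q$ for which no two consecutive indices are good. Lemma \ref{tracelemma} gives
\begin{align}\label{loss}
\mathcal T_q(\mathbf h,\mathbf u)\ll_r q^\epsilon D(\mathbf h,\mathbf u).
\end{align}

Fix a divisor $D>1$ of $q$. We estimate the probability that $D(\mathbf h,\mathbf u)=D$. Say that $h_i$ is \emph{tied} at $p$ if $p|h_i$, and that $u_i$ is tied at $p$ if $u_i\equiv u_j\bmod p$ for some $1\le j<i$. If $t$ variables are tied at $p$, then at most $2t$ indices fail to be good. For $p|D$ at least $r/2$ indices fail, so at least $r/4$ variables are tied.

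For each $p|D$ specify which variables are tied, and for each tied $u_i$ specify an earlier $u_j$ congruent to it. There are at most $(2r)^r$ choices at each prime, and so $O_r(q^\epsilon)$ choices altogether. For a variable $z$ let $D_z$ be the product of the primes $p|D$ at which it is tied. Then $\prod_zD_z\ge D^{r/4}$. Once the earlier variables are known, $z$ is confined to one class modulo $D_z$. The specified pattern therefore has probability
\begin{align*}
\ll_r\prod_z\min(D_z,H)^{-1}.
\end{align*}
Write $\min(D,H)=D^\theta$ with $0<\theta\le1$. Since $D_z\le D$ we have $\min(D_z,H)\ge D_z^\theta$, and hence
\begin{align*}
\prod_z\min(D_z,H)\ge\min(D,H)^{r/4}\ge D,
\end{align*}
because $r\ge4$ and $H^{r/4}\ge q$. It follows that $\mathbb E\,D(\mathbf h,\mathbf u)\ll_r q^\epsilon\sum_{D|q}1\ll q^\epsilon$. We conclude by (\ref{expect}) and (\ref{loss}).
\endproof

\subsection{Dilations}
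Take $r=\lceil8/\delta\rceil$, so that $r\le9/\delta$, and let $Y$ be as in Lemma \ref{moment}. Then $L:=Y/M\gg q^{\delta/2}$. Put $\sigma=\|U_M\|$ and choose a unit vector $v$ with $\|U_Mv\|=\sigma$.

For each prime $l\in(L/2,L]$ not dividing $q$, define $v_l(lm)=v(m)$ for $m\le M$, and let $v_l$ vanish elsewhere. There are $\gg L/\log L$ such primes. Each $v_l$ is a unit vector supported in $[1,Y]$. Since $U(ln,lm)=U(n,m)$, we have $\|U_Yv_l\|\ge\sigma$. By Jensen's inequality,
\begin{align}\label{jensen}
\big\langle(U_Y^*U_Y)^rv_l,v_l\big\rangle\ge\|U_Yv_l\|^{2r}\ge\sigma^{2r}.
\end{align}
An integer up to $q$ has $O(1/\delta)$ prime factors exceeding $L/2$, so it lies in the support of $O(1)$ of the $v_l$. Thus $\|\sum_lc_lv_l\|^2\ll\sum_l|c_l|^2$ for all $c_l$. Equivalently, the operator $\sum_lv_lv_l^*$ has norm $O(1)$. Summing (\ref{jensen}) over $l$, we obtain
\begin{align*}
\frac L{\log L}\,\sigma^{2r}\ll\tr\,(U_Y^*U_Y)^r\ll q^\epsilon.
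\end{align*}
Therefore $\sigma\ll q^{\epsilon-\delta/(4r)}\le q^{\epsilon-\delta^2/36}$, which proves Theorem \ref{bilinear}.

\section{An upper bound for the trace}

It remains to prove Lemma \ref{tracelemma}. We write the trace as an exponential sum, and regard it as a function of the two variables $h_i$ with good indices. Its mean square is easily seen to be bounded. The main point is that its cohomology does not jump at any nonzero value of these variables, which turns the mean square bound into a pointwise one.

\subsection{Passage to the projective line}
By cyclic symmetry we may suppose that the good indices are $1$ and $2$. The substitution $m\mapsto bm$ multiplies each $h_i$ by $b$ and reduces us to $b=1$. We shall use the following remark several times: in a product of contractions, replacing one factor by a contraction that differs from it in rank $O(1)$ changes the trace by $O(1)$. As $S^\star(x;p)=S(x;p)-1/(p-1)$, it is thus enough to treat the kernel $S$.

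Let $F$ be any finite extension of $\mathbb F_p$, and let $\psi(x)=e(\operatorname{Tr}_{F/\mathbb F_p}(x)/p)$. Let $E_h$ act on $\ell^2(F^\times)$ as multiplication by $\psi(hm)$. Define isometries $J$ and $J_u$ (for $u\in F$) from $\ell^2(F^\times)$ to $\ell^2(\PP(F))$ by the matrices
\begin{align*}
J(x,n)=\frac{\psi(-nx)}{|F|^{1/2}},\qquad J_u(x,m)=\frac1{|F|^{1/2}}\,\psi\Big(\frac1{m(x-u)}\Big),
\end{align*}
where $J(\infty,n)=0$, $J_u(u,m)=0$ and $1/\infty=0$. Put $A_{u,h}=J_uE_hJ_u^*$. This is a contraction, with matrix
\begin{align}\label{kernel}
A_{u,h}(x,y)=\frac1{|F|}\sum_{m\in F^\times}\psi\Big(hm+\frac1m\Big(\frac1{x-u}-\frac1{y-u}\Big)\Big)
\end{align}
for $x,y\ne u$, and zero otherwise.

When $F=\mathbb F_p$ we have
\begin{align*}
(J^*J_u)(n,m)=\frac1p\sum_{x\ne u,\infty}\psi\Big(nx+\frac1{m(x-u)}\Big)=\psi(un)\,U(n,m).
\end{align*}
So the $i$-th factor in (\ref{word}) is $J^*A_{u_i,h_i}J$. Now $JJ^*$ is a projection of corank $2$, and so is $A_{u,0}$. By the remark above, at a cost of $O_r(1)$ we may remove every $JJ^*$, and every factor with $h_i=0$. The indices $1$ and $2$ survive and remain good.

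After renumbering, we may therefore assume that $r\ge2$, that $h_3,\dots,h_r\in\mathbb F_p^\times$, and that each of $u_1$ and $u_2$ differs from every other $u_i$. Keeping these parameters fixed, define
\begin{align*}
t_F(h_1,h_2)=\tr\,(A_{u_1,h_1}A_{u_2,h_2}\cdots A_{u_r,h_r})\qquad(h_1,h_2\in F).
\end{align*}
Our task is to show that $t_{\mathbb F_p}(h_1,h_2)\ll_r1$ whenever $h_1h_2\ne0$.

\begin{lemma}[\bf Mean square]\label{meansq}
For every $F$ we have
\begin{align}
\sum_{h_1,h_2\in F}|t_F(h_1,h_2)|^2\le4|F|^2.
\end{align}
\end{lemma}

\proof
Let $P=J_{u_1}^*J_{u_2}$ and $Q=J_{u_2}^*A_{u_3,h_3}\cdots A_{u_r,h_r}J_{u_1}$. Then
\begin{align*}
t_F(h_1,h_2)=\sum_{m_1,m_2\in F^\times}\psi(h_1m_1+h_2m_2)P(m_1,m_2)Q(m_2,m_1).
\end{align*}
A M\"obius transformation sending $u_1,u_2$ to $0,\infty$ turns $|F|P(m_1,m_2)$ into a Kloosterman sum times a root of unity. By Weil's bound, $|P(m_1,m_2)|^2\le4/|F|$. As $Q$ is a contraction, $\sum|Q(m_2,m_1)|^2\le|F|$. The claim follows from Plancherel's formula.
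\endproof

\subsection{The family of sheaves}
Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and let $\mathcal L_\psi$ be the Artin--Schreier sheaf. Let $\K$ be the Kloosterman sheaf on the affine line, whose stalk at $t$ is $H^1_c(\Gm,\mathcal L_\psi(m+t/m))$. The other cohomology groups vanish, so its trace function is $-\sum_{m}\psi(m+t/m)$. We need two local facts (see \cite[Sommes trig., 7.8]{sga} and \cite[4.1.1, 10.4.5]{gkm}).
\begin{itemize}
\item[(K1)] $\K$ is lisse on $\Gm$ and tamely ramified at $0$, where its stalk is the space of inertia invariants.
\item[(K2)] On the punctured strict henselization at $\infty$, $\K$ is the direct image under $s\mapsto t=s^2$ of $\mathcal L_\psi(2s)$ tensored with a Kummer sheaf.
\end{itemize}

For $\mathbf x\in(\PP)^r$, with $x_{r+1}=x_1$, put
\begin{align*}
\varphi_i(\mathbf x)=\frac1{x_i-u_i}-\frac1{x_{i+1}-u_i}.
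\end{align*}
Regard $h_1,h_2$ as coordinates on $\Gm^2$, and let $\pi:(\PP)^r\times\Gm^2\to\Gm^2$ be the projection. Let $\K(h_i\varphi_i)$ be the pullback of $\K$ by $h_i\varphi_i$ on the open set $x_i,x_{i+1}\ne u_i$, extended by zero. Set
\begin{align*}
\F=\bigotimes_{i=1}^r\K(h_i\varphi_i).
\end{align*}
By (\ref{kernel}) and the trace formula, for $h_1,h_2\in F^\times$ we have
\begin{align}\label{gl}
t_F(h_1,h_2)=|F|^{-r}\sum_n(-1)^{n+r}\tr\big(\mathrm{Frob}_F\,\big|\,(R^n\pi_*\F)_{(h_1,h_2)}\big).
\end{align}

\begin{lemma}\label{lisse}
The sheaves $R^n\pi_*\F$ are lisse on $\Gm^2$, and the sum of their ranks is $O_r(1)$.
\end{lemma}

\proof
As $\pi$ is proper, the first assertion follows if $\F$ is locally acyclic relative to $\pi$ \cite[Th.\ finitude, Appendice, 2.4]{sga}. This is a condition on strict henselizations, and it holds for any sheaf pulled back from $(\PP)^r$ \cite[Th.\ finitude, 2.16]{sga}. We show that near each point a change of coordinates puts $\F$ in that form.

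Fix a geometric point of $(\PP)^r\times\Gm^2$, with coordinates $x_i^0$ in the first factor, and let $\OO$ be the strict henselization there. Define
\begin{align*}
w_i=\begin{cases}u_j+(x_i-u_j)/h_j&\text{if }x_i^0=u_j\text{ with }j\in\{1,2\},\\ x_i&\text{otherwise.}\end{cases}
\end{align*}
The map $(\mathbf x,h_1,h_2)\mapsto(\mathbf w,h_1,h_2)$ is an automorphism over $\Gm^2$ that fixes our point. Let $g_1=g_2=1$ and $g_i=h_i$ for $i\ge3$, so that all the $g_i$ are constants. It is enough to prove that for each $i$ the functions
\begin{align*}
t=g_i\varphi_i(\mathbf w)\qquad\text{and}\qquad t'=h_i\varphi_i(\mathbf x)
\end{align*}
give isomorphic sheaves $\K(t)$ and $\K(t')$ on $\operatorname{Spec}\OO$.

Observe that whenever $x_k^0=u_i$, we have
\begin{align}\label{polar}
\frac{g_i}{w_k-u_i}=\frac{h_i}{x_k-u_i}.
\end{align}
For $i\in\{1,2\}$ this is the definition of $w_k$. For $i\ge3$ it holds because $u_i\ne u_1,u_2$, so that $w_k=x_k$. There are now three cases.

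\emph{Case 1: both $x_i^0$ and $x_{i+1}^0$ equal $u_i$.} By (\ref{polar}) we have $t=t'$. The two sheaves are extended by zero along the same divisors, so they are equal.

\emph{Case 2: exactly one of them equals $u_i$.} By (\ref{polar}) we have $t'=t+c$ with $c\in\OO$, while $1/t$ lies in the maximal ideal. Since $p$ is odd, $t'=tv^2$ for some $v\in1+t^{-1}\OO$. So the double covers in (K2) for $t$ and for $t'$ are both given by the strictly henselian local ring $\OO'=\OO[t^{-1/2}]$. On this cover $\sqrt{t'}/\sqrt t=v$ is a unit, and
\begin{align*}
\sqrt{t'}-\sqrt t=\sqrt t\,(v-1)\in\OO'.
\end{align*}
The Kummer sheaf of a unit and the Artin--Schreier sheaf of a regular function are trivial on $\operatorname{Spec}\OO'$. Hence $\K(t)\cong\K(t')$ away from the divisor $1/t=0$, and both vanish on it.

\emph{Case 3: neither equals $u_i$.} Here $t,t'\in\OO$. If $x_i^0\ne x_{i+1}^0$ then both are units, and by (K1) both sheaves are constant of rank $2$. If $x_i^0=x_{i+1}^0$ then the same transformation has been applied to $x_i$ and $x_{i+1}$. So $t$ and $t'$ are both local equations for the divisor $x_i=x_{i+1}$, and $t'=vt$ for a unit $v$. This unit has roots in $\OO$ of every order prime to $p$. Thus $t$ and $t'$ induce the same map to the tame inertia group at $0$, and (K1) gives $\K(t)\cong\K(t')$.

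This proves that the sheaves are lisse. For the ranks, the K\"unneth formula shows that the stalk of $R^n\pi_*\F$ is
\begin{align*}
H_c^{n+r}\Big(\prod_{i=1}^r\big(\PP\setminus\{u_{i-1},u_i\}\big)\times\Gm^r,\ \mathcal L_\psi\Big(\sum_{i=1}^r\Big(h_im_i+\frac{\varphi_i(\mathbf x)}{m_i}\Big)\Big)\Big).
\end{align*}
The functions $1/(x_i-u_i)$, $1/(x_i-u_{i-1})$, $m_i$ and $1/m_i$ embed this variety in $\mathbb A^{4r}$. There it is cut out by $2r$ equations of degree at most $2$, and the argument of $\mathcal L_\psi$ is a polynomial of degree at most $2$. By Katz \cite[Theorem 12]{betti}, the sum of the compactly supported Betti numbers is bounded in terms of the ambient dimension, the number of equations and the degrees. It is therefore $O_r(1)$.
\endproof

\subsection{Weights}
We now read off the weights from the mean square, in the manner of Hooley \cite{hooley} (compare also \cite{fkms}). By (\ref{gl}) and Lemma \ref{lisse}, on $(F^\times)^2$ we may write
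\begin{align*}
t_F=\sum_jn_j\,t_{\mathcal V_j,F}.
\end{align*}
Here the $\mathcal V_j$ are pairwise non-isomorphic irreducible lisse sheaves on $\Gm^2$ over $\mathbb F_p$, with trace functions $t_{\mathcal V_j,F}$, and the $n_j$ are nonzero integers with
\begin{align}\label{ranks}
\sum_j|n_j|\operatorname{rank}\mathcal V_j\ll_r1.
\end{align}
If the sum is empty there is nothing to prove. By Deligne \cite[3.3.1, 3.4.1]{weil2}, each $\mathcal V_j$ is pure of some weight $\omega_j$. Let $\omega$ be the largest of these weights. We claim that $\omega\le0$.

Keep $p$ fixed and let $F=\mathbb F_{p^k}$ with $k\to\infty$. If $\omega_j=\omega_{j'}=\omega$, then by the trace formula and \cite[3.3.1]{weil2} the quantity
\begin{align}\label{corr}
|F|^{-2-\omega}\sum_{h_1,h_2\in F^\times}t_{\mathcal V_j,F}(h_1,h_2)\overline{t_{\mathcal V_{j'},F}(h_1,h_2)}
\end{align}
differs by $o(1)$ from the trace of $\mathrm{Frob}_p^k$ on the geometric coinvariants of $\mathcal V_j\otimes\mathcal V_{j'}^\vee$. This tensor product is semisimple and pure of weight $0$. So the eigenvalues of $\mathrm{Frob}_p$ on the coinvariants have modulus $1$. By Schur's lemma, the eigenvalue $1$ occurs once if $j=j'$ and not at all otherwise. Accordingly, the Ces\`aro mean in $k$ of (\ref{corr}) tends to $1$ or to $0$.

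The constituents of smaller weight contribute $o(1)$. Hence the Ces\`aro mean of
\begin{align*}
|F|^{-2-\omega}\sum_{h_1,h_2\in F^\times}|t_F(h_1,h_2)|^2
\end{align*}
tends to $\sum_{\omega_j=\omega}n_j^2\ge1$. By Lemma \ref{meansq} the same expression is at most $4|F|^{-\omega}$, and so $\omega\le0$.

It follows that $|t_{\mathcal V_j,\mathbb F_p}|\le\operatorname{rank}\mathcal V_j$ at every point of $(\mathbb F_p^\times)^2$. By (\ref{ranks}) we get $t_{\mathbb F_p}(h_1,h_2)\ll_r1$ for all nonzero $h_1$ and $h_2$. This proves Lemma \ref{tracelemma}, and with it the three theorems. \qed

\end{document}
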